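\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\re}{{\rm Re}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\Hom}{{\rm Hom}}

\newtheorem{main}{Theorem}
\newtheorem{prop}[main]{Proposition}
\newtheorem{lemma}[main]{Lemma}
\newtheorem{cor}[main]{Corollary}
\newtheorem{defi}[main]{Definition}
\newtheorem{rem}[main]{Remark}

\title{Complete subvarieties of moduli space, Kodaira fibrations, and Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This article concerns complete subvarieties of the moduli spaces $\M_g$ and $\M_{g,n}$ of smooth complex curves. We begin by building a Kodaira fibration of genus $3$ whose fibers all cover one fixed elliptic curve. Next we apply the Atiyah--Kodaira construction to it in family, and obtain a complete subvariety of dimension $d$ in $\M_g$ for every $g\ge 3\cdot 2^{d-1}$. In particular $\M_6$ and $\M_7$ contain complete surfaces, which was known only in positive characteristic. It also follows that the maximal dimension of a complete subvariety of $\M_{3,n}$ is $2$ for all $n\ge 1$. Lastly, we show that the lifting property on which the results in positive characteristic rest is false over $\C$: for each $g\ge 3$, some complete surface in $\M_{g,1}$ is not the image of any complete subvariety of $\M_{g,2}$.
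\end{abstract}

\tableofcontents

\section{Introduction}

A {\it complete family} of genus $g\ge 2$ and dimension $d$ is a smooth projective morphism $\pi : X\to Y$ onto a $d$-dimensional projective variety, whose fibers are connected curves of genus $g$ and whose classifying map $Y\to \M_g$ is finite. When $Y$ is a smooth curve, $X$ is a {\it Kodaira fibration}; the first examples are due to Kodaira and Atiyah~\cite{Ati,Kod}. The images of the classifying maps of complete families are exactly the complete subvarieties of $\M_g$, and it is an old problem to decide which dimensions occur. See~\cite[Ch.~2]{HM} for an introduction, and~\cite{Choi,Diaz,GDH,GR,Stewart,Zaal6,Zaal} for a sample of the literature.

The article has three parts. In the first one we use a compact Shimura curve to construct a Kodaira fibration of genus $3$ with a map to a fixed elliptic curve (Section~\ref{sec:three}). In the second one we feed this example into an inductive construction, which improves the known lower bounds for the dimension of complete subvarieties of $\M_g$ and $\M_{g,n}$ over $\C$ (Section~\ref{sec:induction}). In the third one we prove, by means of projective structures, that a general Kodaira fibration could not have served as the starting point (Section~\ref{sec:lifting}).

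\vspace{.3cm}

{\noindent \bf Convention.} Varieties are irreducible and, unless another field is mentioned, defined over $\C$. Dimensions are complex dimensions. We write $\M_{g,n}$ for the coarse moduli space of smooth curves of genus $g$ with $n$ distinct ordered points, and $\A_g$ for that of principally polarized abelian varieties of dimension $g$.

\vspace{.3cm}

Let us recall what is known. Diaz~\cite{Diaz} proved that a complete subvariety of $\M_g$ has dimension at most $g-2$. For $g\ge 3$, the Satake compactification provides a complete curve through every point of $\M_g$. Towers of ramified coverings provide complete subvarieties of dimension $d$ for $g\ge 2^{d+1}$, see~\cite{Zaal}. To our knowledge this was the best result over $\C$, so that complete surfaces were available only for $g\ge 8$.

More is known in characteristic $p>2$. Zaal~\cite{Zaal6} constructed there a complete surface in $\M_6$, leaving open the case of characteristic zero. Choi~\cite{Choi} later obtained complete subvarieties of dimension $d$ for all $g\ge 3\cdot 2^{d-1}$. Both proofs depend on the semiampleness of certain line bundles, a phenomenon particular to positive characteristic~\cite{Keel}. Our main result settles the complex case.

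\begin{main}\label{thm:Mg} Let $d\ge 1$ and $g\ge 3\cdot 2^{d-1}$. Then the moduli space $\M_g$ of smooth complex curves of genus $g$ contains a complete subvariety of dimension $d$. In particular $\M_6$ and $\M_7$ contain complete surfaces.
\end{main}

With marked points one gains a dimension, and in genus $3$ the result is optimal.

\begin{main}\label{thm:Mgn} Let $d\ge 1$, $g\ge 3\cdot 2^{d-1}$ and $n\ge 1$. Then $\M_{g,n}$ contains a complete subvariety of dimension $d+1$. For every $n\ge 1$, the maximal dimension of a complete subvariety of $\M_{3,n}$ is equal to $2$.
\end{main}

The proofs follow the strategy of Llosa Isenrich and Py~\cite[\S 5]{LIP}, which extends work of Miller~\cite{Miller}. One pulls a family back to a finite cover of its own total space, finds disjoint sections there, and takes a double covering ramified along them. In~\cite{LIP} the sections are separated by a free involution. Creating that involution requires an unramified covering of the fibers, and one step takes the genus from $g$ to $4g-2$. We separate the sections by the translations of an elliptic curve instead, as Gonz\'alez D\'iez and Harvey~\cite{GDH} did for a single curve of genus $2$. One step then takes $g$ to $2g$. The structure needed for this is the following.

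\begin{defi}\label{def:covers} Let $E$ be an elliptic curve. A complete family of covers of $E$ is a complete family $\pi : X\to Y$ together with a morphism $\varphi : X\to E$ which is nonconstant on every fiber of $\pi$.
\end{defi}

Starting from one curve of genus $2$, this procedure gives back the bound $2^{d+1}$. The new ingredient is that a one-dimensional family of this kind exists already in genus $3$.

\begin{main}\label{thm:three} Let $E$ be an elliptic curve without complex multiplication. There exists a Kodaira fibration $X\to B$ with fibers of genus $3$ and a morphism $X\to E$ which is nonconstant on every fiber.
\end{main}

The Jacobians of the fibers are obtained by gluing $E$ to abelian surfaces with quaternionic multiplication. Gluing along torsion subgroups is a classical operation, see~\cite{BL,FK}. The closest earlier work that we know of is that of Flapan, on the monodromy of Kodaira fibrations of genus $3$~\cite{Fla1} and on complete families of indecomposable non-simple abelian varieties~\cite{Fla2}. The difficulty is to make sure that {\it no} member of the family is a product. We deduce this from the fact that the norm form of a division algebra does not represent zero.

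We now come to the third part. Choi's results in positive characteristic come from a lifting property: there, every complete subvariety of $\M_{g,n}$ is the image of a complete subvariety of $\M_{g,n+1}$. This also gives complete surfaces through a general point of $\M_{g,n}$ for $g\ge 3$ and $n\ge 1$~\cite{Choi}. Keel~\cite{Keel} showed that the semiampleness statement used in the proof fails in characteristic zero. We show that the lifting property itself fails.

\begin{main}\label{thm:diag} Let $X\to B$ be a Kodaira fibration. Assume that the Jacobian of at least one fiber has Picard number $1$. Then every complete surface in $X\times_B X$ meets the diagonal.
\end{main}

\begin{cor}\label{cor:lift}
\begin{enumerate}
\item For every $g\ge 3$ there is a complete surface in $\M_{g,1}$ which is not the image of a complete subvariety of $\M_{g,2}$.
\item Let $n\ge 2$. If $(C,x_1,\ldots ,x_n)$ lies on a complete surface in $\M_{3,n}$, then $\Jac(C)$ has Picard number at least $2$. In particular no complete surface passes through a very general point of $\M_{3,n}$.
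\end{enumerate}
\end{cor}

The lower bound in Theorem~\ref{thm:Mg} is still logarithmic in $g$, and we do not decide whether $\M_4$ or $\M_5$ contains a complete surface.

\vspace{.3cm}

Theorem~\ref{thm:three} is proved in Section~\ref{sec:three}, and Theorems~\ref{thm:Mg} and~\ref{thm:Mgn} in Section~\ref{sec:induction}. Section~\ref{sec:lifting} treats Theorem~\ref{thm:diag} and its corollary; the only earlier result that it uses is the elementary Lemma~\ref{lem:conf}. In Section~\ref{sec:remarks} we observe that the genus $6$ cannot be lowered by any construction with Galois coverings.


\section{A Kodaira fibration of genus three}\label{sec:three}

In Section~\ref{sec:prelim} we reduce Theorem~\ref{thm:three} to a question about abelian threefolds. In Section~\ref{sec:qm} we construct a family of polarized abelian surfaces without short lattice vectors, and in Section~\ref{sec:glue} we glue it to $E$.

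\subsection{Preliminary results}\label{sec:prelim}

We describe a polarized abelian variety by a real vector space $V$ with a complex structure $J$, a lattice $\Lambda\subset V$, and a $J$-invariant alternating form $\omega$. The form is integral on $\Lambda$, and $h(x)=\omega(x,Jx)$ is positive definite. The polarization is principal if $\omega$ is unimodular on $\Lambda$. The {\it degree} of an elliptic curve $F\subset V/\Lambda$ is $|\omega(x,y)|$, where $x,y$ is a basis of the lattice of $F$. This is also the area of $F$ for the Euclidean metric $h$.

A principally polarized abelian variety is {\it decomposable} if it is a nontrivial product of principally polarized abelian varieties. In dimension $3$, one of the factors is then an elliptic curve of degree $1$. We use the following classical result~\cite{OU}.

\begin{main}[Torelli; Oort and Ueno]\label{thm:OU} The morphism $\M_3\to \A_3$ sending a curve to its Jacobian is injective. Its image is the set of indecomposable principally polarized abelian threefolds.
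\end{main}

\begin{lemma}\label{lem:curves} Let $P\to B_0$ be a family of indecomposable principally polarized abelian threefolds, with a level $3$ structure, over a smooth projective curve. There exist a smooth projective curve $B$, a finite map $B\to B_0$, and a smooth family of curves $X\to B$ whose relative Jacobian is the pullback of $P$.
\end{lemma}
{\it Proof.} The map $\M_3\to \A_3$ is an injective morphism between normal complex varieties of the same dimension. By Zariski's main theorem it is an isomorphism onto the open set $\A_3^{\rm ind}$ of indecomposable points. Let $\M_3(3)$ and $\A_3^{\rm ind}(3)$ be the corresponding fine moduli spaces with level $3$ structure. Both are finite over $\A_3^{\rm ind}$, so the surjective morphism $\M_3(3)\to \A_3^{\rm ind}(3)$ is finite. We take for $B$ the normalization of a component of $B_0\times_{\A_3^{\rm ind}(3)}\M_3(3)$ which dominates $B_0$, and for $X$ the pullback of the universal curve.\hfill $\Box$

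\subsection{Abelian surfaces with quaternionic multiplication}\label{sec:qm}

General references for this section are~\cite{BL,Voight}. Let $Q$ be the quaternion algebra over $\Q$ with basis $1,i,j,k$, where
$$i^2=-1,\qquad j^2=3,\qquad k=ij=-ji.$$
Let $O$ be the order $\Z+\Z i+\Z j+\Z k$. For $x=x_0+x_1i+x_2j+x_3k$ we write $\re(x)=x_0$, $\bar{x}=2x_0-x$ and
$$N(x)=x\bar{x}=x_0^2+x_1^2-3x_2^2-3x_3^2.$$
A nonzero sum of two rational squares has even $3$-adic valuation. Hence $N$ does not vanish on $Q-\{0\}$, the algebra $Q$ is a division algebra, and
\begin{equation}\label{eq:norm}
|N(x)|\ge 1\quad \mbox{for all } x\in O-\{0\}.
\end{equation}
We identify $Q_{\R}=Q\otimes \R$ with $M_2(\R)$, so that $N$ becomes the determinant.

Put $\nu=4i+j$. Then $\nu^2=-13$ and $N(\nu)=13$. We define
$$\omega(x,y)=\re(\bar{x}\,\nu\, y).$$
This form is integral on $O$. Since $\re(ab)=\re(ba)$, it satisfies
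\begin{equation}\label{eq:inv}
\omega(xg,yg)=N(g)\,\omega(x,y)\qquad (x,y,g\in Q_{\R}).
\end{equation}
In particular $\omega(x,x)=N(x)\,\omega(1,1)=0$, so $\omega$ is alternating.

\begin{lemma}\label{lem:type} The lattice $O$ has a basis $a_1,b_1,a_2,b_2$ with $\omega(a_1,b_1)=1$ and $\omega(a_2,b_2)=39$, the two planes $\langle a_1,b_1\rangle$ and $\langle a_2,b_2\rangle$ being orthogonal for $\omega$.
\end{lemma}
{\it Proof.} The form $\re(\bar{x}y)$ has determinant $9$ on $O$, and left multiplication by $\nu$ has determinant $N(\nu)^2=13^2$. So $\omega$ has determinant $39^2$, and its two elementary divisors have product $39$. The first one is $1$, because $\omega(1,i)=-4$ and $\omega(1,j)=3$ are coprime.\hfill $\Box$

\vspace{.3cm}

Let $J_0=-\nu/\sqrt{13}$ and
$$\HH=\{gJ_0g^{-1} : g\in {\rm SL}_2(\R)\}.$$
Each $J\in \HH$ satisfies $J^2=-1$, $\re(J)=0$ and $N(J)=1$. Right multiplication by $J$ is therefore a complex structure on $Q_{\R}$, and it preserves $\omega$ by~\eqref{eq:inv}. We denote by $A_J$ the torus $Q_{\R}/O$ with this complex structure. Left multiplications are complex linear, so $Q$ is a subalgebra of ${\rm End}(A_J)\otimes \Q$.

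Sending $J$ to its $(-\sqrt{-1})$-eigenline in the space $\C^2$ of row vectors identifies $\HH$ with one component of $\mathbb{P}^1(\C)-\mathbb{P}^1(\R)$. The corresponding eigenspace of $J$ in $M_2(\C)$ consists of the matrices whose rows lie in that line. It varies holomorphically, so the $A_J$ form a holomorphic family over $\HH$.

The next estimate is the main point of the construction.

\begin{prop}\label{prop:short} For every $J\in \HH$, the quadratic form $h_J(x)=\omega(x,xJ)$ is positive definite, and $h_J(x)\ge \sqrt{13}$ for all $x\in O-\{0\}$.
\end{prop}
{\it Proof.} The form $N$ has signature $(2,2)$ and is positive definite on the plane $\R+\R\nu$. It is thus negative definite on the orthogonal plane, whose elements anticommute with $\nu$. Write $x=x'+x''$ according to this decomposition. Then $\nu x\nu=-13(x'-x'')$, and
$$h_{J_0}(x)=\sqrt{13}\,\big(N(x')-N(x'')\big).$$
This is positive definite. If $J=gJ_0g^{-1}$, then $h_J(x)=h_{J_0}(xg)$ by~\eqref{eq:inv}, so $h_J$ is positive definite too.

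On the space $\{\re=0\}$ the form $N$ has signature $(1,2)$, and the associated bilinear form is $-\re(pq)$. If $p,q$ lie in this space and have positive norm, the reverse Cauchy--Schwarz inequality gives
$$|\re(pq)|\ge \sqrt{N(p)N(q)}.$$
Let $x\in O-\{0\}$. We apply this to $q=J$ and $p=\bar{x}\nu x$, for which $\re(p)=0$ and $N(p)=13\,N(x)^2>0$. We get $h_J(x)\ge \sqrt{13}\,|N(x)|$, and conclude by~\eqref{eq:norm}.\hfill $\Box$

\begin{cor}\label{cor:nodeg1} For every $J\in \HH$, the form $\omega$ is a polarization of $A_J$, and $A_J$ contains no elliptic curve of degree $1$.
\end{cor}
{\it Proof.} The first assertion is the positivity of $h_J$. The lattice of an elliptic curve of degree $1$ would be a sublattice of $O$ of rank $2$ and of covolume $1$ for $h_J$. By Minkowski's theorem it would contain a nonzero vector $x$ with $h_J(x)\le 4/\pi<\sqrt{13}$.\hfill $\Box$

\subsection{Gluing to a fixed elliptic curve}\label{sec:glue}

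Let $E=\C/\Lambda_E$ be an elliptic curve with ${\rm End}(E)=\Z$, and let $a_3,b_3$ be a positively oriented basis of $\Lambda_E$. We extend $\omega$ to $V=Q_{\R}\oplus \C$ by making the two summands orthogonal and setting $\omega(a_3,b_3)=39$. Define
$$u=\frac{a_2+a_3}{39},\qquad v=\frac{b_2-b_3}{39},\qquad \Lambda=(O\oplus \Lambda_E)+\Z u+\Z v.$$
The vectors $u$ and $v$ pair integrally with $O\oplus \Lambda_E$, and $\omega(u,v)=0$. So $\omega$ is integral on $\Lambda$. Its determinant on $O\oplus \Lambda_E$ is $39^4$, and this sublattice has index $39^2$. Hence $\omega$ is unimodular on $\Lambda$. Moreover
$$\Lambda\cap Q_{\R}=O,\qquad \Lambda\cap \C=\Lambda_E.$$
For $J\in \HH$ we let $P_J=V/\Lambda$, with the complex structure $J$ on the first summand and the usual one on the second. This is a principally polarized abelian threefold. It contains the polarized surface $A_J$, and it contains $E$ as an elliptic curve of degree $39$.

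\begin{prop}\label{prop:indec} For every $J\in \HH$, the threefold $P_J$ is indecomposable.
\end{prop}
{\it Proof.} We first check that $\Hom(E,A_J)=0$. Since ${\rm End}(E)=\Z$, the dimension of $\Hom(E,A_J)\otimes \Q$ is the multiplicity of $E$ as an isogeny factor of $A_J$, which is at most $2$. This space is also a left module over the division algebra $Q$, so its dimension is divisible by $4$. It is therefore zero.

Now let $F\subset P_J$ be an elliptic curve. The two projections of $V$ define elements of $\Hom(F,A_J)\otimes \Q$ and of $\Hom(F,E)\otimes \Q$. By the previous paragraph one of them vanishes. So either $F=E$, which has degree $39$, or $F\subset A_J$, and then $F$ does not have degree $1$ by Corollary~\ref{cor:nodeg1}.\hfill $\Box$

\vspace{.3cm}

\noindent {\it Proof of Theorem~\ref{thm:three}.} Let
$$\Gamma=\{\gamma\in O : N(\gamma)=1,\ \gamma\equiv 1 \ {\rm mod}\ 117\,O\}.$$
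As $Q$ is a division algebra, $\Gamma$ is a cocompact lattice in ${\rm SL}_2(\R)$, see~\cite{Voight}. We let $\gamma\in \Gamma$ act on $V$ by $(x,z)\mapsto (x\gamma^{-1},z)$. This map preserves $\omega$ and carries the complex structure $J$ to $\gamma J\gamma^{-1}$. The projection of $\Lambda$ to $Q_{\R}$ lies in $\frac{1}{39}O$, and $117=3\cdot 39$. So $\Gamma$ preserves $\Lambda$ and acts trivially on $\Lambda/3\Lambda$. In particular it is torsion-free.

It follows that the $P_J$ descend to a family $P\to B_0$ of principally polarized abelian threefolds, with level $3$ structure, over the compact Riemann surface $B_0=\Gamma\backslash \HH$. Its classifying map is algebraic by Chow's theorem. It is nonconstant, because distinct points of $\HH$ give distinct complex structures on $V$. The projection $V\to \C$ is $\Gamma$-invariant and maps $\Lambda$ onto $\frac{1}{39}\Lambda_E$. It induces a morphism
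$$\psi : P\to \C/\textstyle{\frac{1}{39}}\Lambda_E\simeq E$$
which is a surjective homomorphism on each fiber.

By Proposition~\ref{prop:indec} and Lemma~\ref{lem:curves}, the pullback of $P$ to a finite cover $B$ of $B_0$ is the relative Jacobian of a smooth family $X\to B$ of curves of genus $3$. This family is not isotrivial, so it is a Kodaira fibration. We map $X$ to its relative Jacobian by sending a point $x$ of a fiber $C$ to the class of $4x-K_C$, and we compose with $\psi$. The classes $4(x-y)$, for $x,y\in C$, generate $\Jac(C)$. So the resulting morphism $X\to E$ is nonconstant on $C$.\hfill $\Box$


\section{Complete families of higher dimension}\label{sec:induction}

We now carry out the Atiyah--Kodaira construction in family. As in~\cite[\S 5]{LIP} there are two stages. Section~\ref{sec:sections} produces disjoint sections over a finite cover of the total space, and Section~\ref{sec:double} takes the double covering.

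\subsection{Disjoint sections}\label{sec:sections}

\begin{prop}\label{prop:sections} Let $(\pi : X\to Y,\varphi)$ be a complete family of covers of $E$, of genus $g$ and dimension $d$, and let $n\ge 1$. There is a projective variety $Z$ with a finite surjective morphism $Z\to X$ such that the family $X\times_Y Z\to Z$ has $n$ pairwise disjoint sections, and such that the resulting morphism $Z\to \M_{g,n}$ is finite. In particular $\M_{g,n}$ contains a complete subvariety of dimension $d+1$.
\end{prop}
{\it Proof.} Choose distinct points $e_1=0,e_2,\ldots ,e_n$ of $E$. In the $n$-fold fiber product of $X$ over $Y$, consider the closed subset
$$Z_0=\{(x_1,\ldots ,x_n) : \varphi(x_l)=\varphi(x_1)+e_l \mbox{ for } 1\le l\le n\}.$$
On each fiber of $\pi$ the map $\varphi$ is finite and surjective. Hence the first projection $Z_0\to X$ is finite and surjective. Let $Z$ be an irreducible component of $Z_0$ which maps onto $X$. It is projective of dimension $d+1$.

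The coordinates $x_1,\ldots ,x_n$ are sections of $X\times_Y Z\to Z$. They are disjoint, because at each point of $Z$ their images under $\varphi$ are distinct. The map $X\to \M_{g,1}$ has finite fibers, since $Y\to \M_g$ is finite and curves of genus $g$ have finitely many automorphisms. So the composition $Z\to \M_{g,n}\to \M_{g,1}$ has finite fibers. As $Z$ is projective, $Z\to \M_{g,n}$ is finite.\hfill $\Box$

\vspace{.3cm}

The following well-known observation shows that marked points never contribute more than one dimension.

\begin{lemma}\label{lem:conf} Let $C$ be a smooth projective curve and let $T\subset C^n$ be a closed subvariety on which the $n$ coordinates are everywhere distinct. Then $\dim T\le 1$. If $\dim T=1$, no coordinate is constant on $T$.
\end{lemma}
{\it Proof.} If $\dim T\ge 2$, some pair of coordinates maps $T$ onto $C\times C$, and these two coordinates agree somewhere. If $T$ is a curve, some coordinate maps it onto $C$, and would agree somewhere with any constant coordinate.\hfill $\Box$

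\subsection{Constructing a $(d+1)$-dimensional family}\label{sec:double}

We use the Bloch--Gieseker covering lemma in the following form: a line bundle on a projective variety becomes a square after pullback by a suitable finite surjective morphism~\cite[Theorem 4.1.10]{Laz}.

\begin{prop}\label{prop:step} Assume that there is a complete family of covers of $E$ of genus $g$ and dimension $d$. Then for every $g'\ge 2g$ there is one of genus $g'$ and dimension $d+1$.
\end{prop}
{\it Proof.} Write $g'=2g-1+m$ with $m\ge 1$, and apply Proposition~\ref{prop:sections} with $n=2m$. Let $p : X_Z\to Z$ be the family obtained there and let $D\subset X_Z$ be the sum of the $2m$ sections. Twice in what follows we replace $Z$ by a variety which is finite and surjective over it. This preserves the dimension of $Z$ and the finiteness of $Z\to \M_{g,2m}$.

The line bundle $\OO(D)$ has even degree on the fibers. Its fiberwise square roots thus form a subscheme of the relative Picard scheme which is finite and \'etale of degree $2^{2g}$ over $Z$. We replace $Z$ by a component of this scheme. Since $p$ has a section, there are now line bundles $L$ on $X_Z$ and $M$ on $Z$ with $L^{2}\simeq \OO(D)\otimes p^{\ast}M$. After a second replacement $M$ is a square. Twisting $L$, we may then assume that $L^{2}\simeq \OO(D)$.

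This isomorphism defines a double covering $X'\to X_Z$ ramified along $D$. The morphism $X'\to Z$ is flat and projective. Each of its fibers is a double covering of a curve of genus $g$ ramified at $2m$ distinct points, hence is smooth and connected of genus $g'$. The composition $X'\to X_Z\to X\to E$ is nonconstant on these fibers.

Finally, a curve of genus $g'$ has finitely many involutions, and an involution determines the quotient curve and the set of branch points. So each fiber of $Z\to \M_{g'}$ has finite image in $\M_{g,2m}$, and is therefore finite.\hfill $\Box$

\vspace{.3cm}

We obtain a more precise form of Theorem~\ref{thm:Mg}.

\begin{main}\label{thm:covers} Let $E$ be an elliptic curve without complex multiplication. For all $d\ge 1$ and $g\ge 3\cdot 2^{d-1}$, there is a complete family of covers of $E$ of genus $g$ and dimension $d$.
\end{main}
{\it Proof.} Let $d=1$. The case $g=3$ is Theorem~\ref{thm:three}. For $g\ge 4$, we apply Proposition~\ref{prop:step} to a double covering of $E$ with two branch points, viewed as a family of genus $2$ and dimension $0$. For $d\ge 2$, we apply Proposition~\ref{prop:step} to a family of genus $3\cdot 2^{d-2}$ and dimension $d-1$, which exists by induction.\hfill $\Box$

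\vspace{.3cm}

\noindent {\it Proof of Theorems~\ref{thm:Mg} and~\ref{thm:Mgn}.} Theorem~\ref{thm:Mg} follows by taking the image of the base in $\M_g$. The first assertion of Theorem~\ref{thm:Mgn} follows from Theorem~\ref{thm:covers} and Proposition~\ref{prop:sections}. It gives in particular a complete surface in $\M_{3,n}$. Conversely, let $S\subset \M_{3,n}$ be a complete subvariety. Its image in $\M_3$ has dimension at most $1$ by Diaz's theorem, and the fibers of $S\to \M_3$ have dimension at most $1$ by Lemma~\ref{lem:conf}. Hence $\dim S\le 2$.\hfill $\Box$


\section{The lifting problem and projective structures}\label{sec:lifting}

Throughout this section $\pi : X\to B$ is a Kodaira fibration with fibers of genus $g$, and $K$ is its relative canonical bundle. We need the classical inequality
\begin{equation}\label{eq:K2}
c_1(K)^2>0,
\end{equation}
which expresses the positivity of the signature of $X$, see~\cite[Ch.~V]{BHPV}. Let $W=X\times_B X$, let $\Delta\simeq X$ be the diagonal, and let $\sigma$ be the involution exchanging the factors. We write $K_1,K_2$ for the two pullbacks of $K$ to $W$ and put
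$$L=K_1\otimes K_2\otimes \OO(2\Delta).$$
The normal bundle of $\Delta$ is $K^{-1}$, so the restriction of $L$ to $\Delta$ is trivial.

\subsection{Surfaces disjoint from the diagonal}

For a curve $C$, let $F_1,F_2$ be the classes of the fibers of the two projections of $C\times C$. Recall that the quotient of the N\'eron--Severi group of $C\times C$ by $\Z F_1+\Z F_2$ is ${\rm End}(\Jac(C))$. The diagonal corresponds to the identity, and the exchange of factors to the Rosati involution. The endomorphisms fixed by that involution form a group isomorphic to the N\'eron--Severi group of $\Jac(C)$. For all this see~\cite[Ch.~5 and~11]{BL}.

\begin{lemma}\label{lem:section} Assume that $\Jac(C)$ has Picard number $1$ for some fiber $C$ of $\pi$, and that $W$ contains a complete surface disjoint from $\Delta$. Then some positive power of $L$ has a section whose divisor is $\sigma$-invariant and disjoint from $\Delta$.
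\end{lemma}
{\it Proof.} Let $D$ be the sum of the given surface and of its image under $\sigma$. Every fiber of $W\to B$ meets $\Delta$, so $D$ contains no fiber and cuts a nonzero effective divisor on each of them. On $C\times C$ this divisor is symmetric. By the hypothesis on $C$, its class is $a\Delta+b(F_1+F_2)$ for some integers $a,b$. Its intersection number with $\Delta$ is zero, so $b=a(g-1)$. Its intersection number with the ample class $F_1+F_2$ is then $2ag$, so $a>0$.

The class of $L$ on $C\times C$ is $2\Delta+(2g-2)(F_1+F_2)$. Hence the line bundle $M=\OO(2D)\otimes L^{-a}$ has trivial first Chern class on this fiber of $W\to B$, and thus on every fiber. Since $\sigma^{\ast}M\simeq M$, its restriction to any fiber has the form $P\boxtimes P$. Since $M$ is trivial on $\Delta$, the bundle $P^2$ is trivial. So $M^2$ is trivial on all fibers, and is the pullback of a line bundle on $B$. That bundle becomes trivial on $\Delta\simeq X$, hence is trivial because $\pi_{\ast}\OO_X=\OO_B$. We conclude that $L^{2a}\simeq \OO(4D)$.\hfill $\Box$

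\subsection{Fiberwise projective structures}

We work with local coordinates $(t,z)$ on $X$ in which $t$ comes from $B$. A {\it fiberwise projective structure} is an atlas of such charts whose transition maps are M\"obius transformations in the second coordinate, with coefficients holomorphic in $t$.

The next lemma is a relative version of the classical link between projective structures and bidifferentials with a double pole along the diagonal, for which see~\cite{BR}.

\begin{lemma}\label{lem:proj} Assume that for some $m\ge 1$ the bundle $L^m$ has a section $s$ whose divisor is $\sigma$-invariant and disjoint from $\Delta$. Then $X$ has a fiberwise projective structure.
\end{lemma}
{\it Proof.} A chart $(t,z)$ of $X$ gives a chart $(t,z,w)$ of $W$, in which
$$s=f(t,z,w)\left(\frac{dz\, dw}{(z-w)^2}\right)^{m}$$
with $f$ holomorphic. Under a change of coordinate $z=\phi(t,\zeta)$, $w=\phi(t,\eta)$, one has
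\begin{equation}\label{eq:schwarz}
\frac{dz\, dw}{(z-w)^2}=\left(\frac{1}{(\zeta-\eta)^2}+\frac{1}{6}\,\mathcal{S}(\phi)(t,\zeta)+O(\zeta-\eta)\right)d\zeta\, d\eta .
\end{equation}
Here $\mathcal{S}$ is the Schwarzian derivative in the fiber variable. In particular $f(t,z,z)$ is independent of the chart. It is a nowhere vanishing holomorphic function on $X$, so we may assume that it equals $1$. The section $\sigma^{\ast}s$ has the same divisor as $s$ and the same restriction to $\Delta$. Hence $\sigma^{\ast}s=s$, and $f$ is symmetric in $z$ and $w$.

Near $\Delta$, let $f^{1/m}$ be the root which equals $1$ on $\Delta$. It is symmetric, so $f^{1/m}=1+(z-w)^2r(t,z,w)$ with $r$ holomorphic. The expression
$$\left(\frac{1}{(z-w)^2}+r(t,z,w)\right)dz\, dw$$
is then independent of the chart near $\Delta$. By~\eqref{eq:schwarz}, the function $q(t,z)=6\,r(t,z,z)$ is replaced in the new chart by
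$$q(t,\phi)\,(\partial_{\zeta}\phi)^2+\mathcal{S}(\phi).$$
This is the chain rule for the Schwarzian derivative, so the equation $\mathcal{S}(y)=q$ does not depend on the chart either. It has local solutions $y(t,z)$ which are holomorphic in both variables and satisfy $\partial_z y\neq 0$: take ratios of independent solutions of $\partial_z^2\xi+\frac12 q\,\xi=0$. Two such solutions differ by a M\"obius transformation depending holomorphically on $t$. The charts $(t,y)$ form the required atlas.\hfill $\Box$

\vspace{.3cm}

Such a structure is ruled out by an argument in the spirit of Bott's vanishing theorem~\cite{Bott}.

\begin{lemma}\label{lem:noproj} A Kodaira fibration has no fiberwise projective structure.
\end{lemma}
{\it Proof.} Let $\mathcal{V}\to X$ be the bundle of $2$-jets, taken along the fibers, of vertical vector fields. The order of vanishing filters $\mathcal{V}$, with successive quotients $K^{-1}$, $\OO_X$ and $K$. Hence ${\rm ch}_2(\mathcal{V})=c_1(K)^2$.

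Suppose that $X$ has a fiberwise projective structure. In each of its charts $(t,y)$, the jets of $\partial_y$, $y\partial_y$ and $y^2\partial_y$ form a frame of $\mathcal{V}$. M\"obius transformations preserve the span of these three vector fields. So the transition matrices $G_{\alpha\beta}$ between the frames are locally functions of $t$ alone.

The Atiyah class ${\rm at}\in H^1(X,\Omega^1_X\otimes {\rm End}\,\mathcal{V})$ is represented by the cocycle $G_{\alpha\beta}^{-1}dG_{\alpha\beta}$, and ${\rm ch}_2(\mathcal{V})$ is a constant multiple of ${\rm tr}({\rm at}\cup {\rm at})\in H^2(X,\Omega^2_X)$, see~\cite{AtiConn}. All entries of this cocycle are multiples of $dt$, so its cup square is zero. Thus $c_1(K)^2=0$, contradicting~\eqref{eq:K2}.\hfill $\Box$

\vspace{.3cm}

Theorem~\ref{thm:diag} is the combination of Lemmas~\ref{lem:section}, \ref{lem:proj} and~\ref{lem:noproj}.

\vspace{.3cm}

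\noindent {\it Proof of Corollary~\ref{cor:lift}.} Let $T\subset \M_g$ be a complete curve. Passing to a finite cover of $T$ by means of a level structure, we find a Kodaira fibration $X\to B$ whose classifying map has image $T$. The morphism $W-\Delta\to \M_{g,2}$ has finite fibers. It is proper, being the part over $\M_{g,2}$ of a morphism from $W$ to the Deligne--Mumford compactification. Its image is the preimage of $T$. Theorem~\ref{thm:diag} therefore implies:

\begin{center}
\begin{minipage}{.88\textwidth}
{\it If the Jacobian of some point of $T$ has Picard number $1$, then no complete subvariety of $\M_{g,2}$ of dimension at least $2$ lies over $T$.}
\end{minipage}
\end{center}

The Jacobian of a very general curve has Picard number $1$. For $g\ge 3$, choose a complete curve $T$ through such a point. The image of $X$ in $\M_{g,1}$ is then a complete surface as in the first assertion.

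For the second assertion, let $S\subset \M_{3,n}$ be a complete surface. By Diaz's theorem and Lemma~\ref{lem:conf}, its image $T$ in $\M_3$ is a curve. The fibers of $S\to T$ are then curves, and by the same lemma the first marked point moves along them. So the image of $S$ in $\M_{3,2}$ is a complete surface lying over $T$. Hence no point of $T$ has a Jacobian of Picard number $1$.\hfill $\Box$


\section{Further remarks}\label{sec:remarks}

The curves on our complete surface in $\M_6$ all carry an involution. The next observation shows that $6$ is the smallest genus in which this can happen.

\begin{prop} Let $S\subset \M_g$ be a complete surface. If every curve parametrized by $S$ has a nontrivial automorphism, then $g\ge 6$.
\end{prop}
{\it Proof.} Choose a complete family with image $S$. Its scheme of fiberwise automorphisms is finite and unramified over the base. After a finite base change we may thus assume that the family has an automorphism of prime order, nontrivial on every fiber, whose fixed locus consists of $n\ge 0$ disjoint sections. Let $h$ be the genus of the quotient curves. A curve has finitely many coverings with given degree and branch points, so we obtain a complete surface in $\M_{h,n}$.

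The spaces $\M_{0,n}$, $\M_{1,n}$ and $\M_2$ are affine. Together with Lemma~\ref{lem:conf}, this excludes $h\le 2$. Diaz's theorem excludes $(h,n)=(3,0)$. In the remaining cases the Riemann--Hurwitz formula gives $2g-2>8$.\hfill $\Box$

\begin{rem} In positive characteristic, the lifting property allows one to start the construction of a complete surface in $\M_6$ from any complete curve in $\M_3$. By Corollary~\ref{cor:lift}, over $\C$ that curve must consist of Jacobians of Picard number at least $2$. So a special family, such as the one in Theorem~\ref{thm:three}, cannot be avoided.
\end{rem}

\end{document}
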